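\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs,amsthm,amssymb,amsmath,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{coloring}{Coloring Step}

\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\base}{\mathsf{base}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Esperet's conjecture fails for\\ monadically stable classes without short holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
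\maketitle

\begin{abstract}
We prove that every function $f$ with $f(\omega)\geq 2\omega+2$ is, for $\omega\geq 2$, the optimal $\chi$-bounding function of a monadically stable class of graphs in which all short cycles span cliques. So the polynomial bounds known for twin-width do not extend to all $\chi$-bounded classes that are tame in the model-theoretic sense. This also refutes the conjectures of Chudnovsky, Cook, Davies, and Oum and of Nguyen on $\chi$-bounded classes of $C_4$-free graphs. The same construction proves the girth conjecture of Gir\~ao et al., and it shows that every class of bounded chromatic number extends to a minimal hereditary class of unbounded chromatic number.
\end{abstract}

\section{Introduction}\label{sec:intro}

A hereditary class of graphs is \emph{$\chi$-bounded} if the chromatic number $\chi$ of its members is bounded by a function of their clique number $\omega$. The first proof that a class is $\chi$-bounded usually gives an exponential function or worse, and in the theory of width parameters such a bound has repeatedly turned out to be far from the truth. Bonamy and Pilipczuk~\cite{BP} obtained a polynomial bound for graphs of bounded cliquewidth. For graphs of bounded twin-width, the exponential bound of Bonnet et al.~\cite{tww3} was made quasi-polynomial by Pilipczuk and Soko\l{}owski~\cite{PS}, and then polynomial by Bourneuf and Thomass\'e~\cite{BT}. If a class of bounded twin-width is also stable, then the bound is even linear~\cite{GPT}. Classes of bounded merge-width are $\chi$-bounded too, and a polynomial bound was conjectured for them; see~\cite{BG}.

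All these classes are \emph{monadically dependent}, which means that first-order logic cannot encode all graphs in their colored members. Monadic dependence does not imply $\chi$-boundedness, and neither does the more restrictive \emph{monadic stability}. Still, the results above suggest a common explanation: perhaps a tame class that is $\chi$-bounded at all has to be polynomially $\chi$-bounded.

Without any tameness assumption, this is a conjecture of Esperet~\cite{Esperet}. It was refuted by Bria\'nski, Davies, and Walczak~\cite{BDW}, who built on a construction of Carbonero et al.~\cite{CHMS} to realize every function $f(\omega)\geq\binom{3\omega+1}{3}$ as an optimal $\chi$-bounding function. Their graphs arise by joining the ends of long directed paths, and they are full of induced $4$-cycles. Chudnovsky, Cook, Davies, and Oum~\cite{CCDO} then began a search for the settings in which Esperet's conjecture survives. They call a class \emph{Pollyanna} if its intersection with every $\chi$-bounded class is polynomially $\chi$-bounded, and they conjectured that the class of $C_4$-free graphs is Pollyanna. Nguyen conjectured that a linear bound holds in this case, and Nguyen and Oum proposed extensions to all excluded complete multipartite graphs; see~\cite{NO}.

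We show that all these hopes fail, and that they fail simultaneously. Recall that a \emph{block graph} is a graph whose $2$-connected components are cliques.

\begin{theorem}\label{thm:main}
Let $f\colon\N\to\N$ satisfy $f(w)\geq 2w+2$ for all $w\geq 2$, let $g\in\N$, and let $h\colon \N\to\N$ be non-decreasing and unbounded. Then there is a hereditary class $\CC$ such that:
\begin{enumerate}[nosep,label=(\roman*)]
\item for every $w\geq 2$, the largest chromatic number of a graph in $\CC$ with clique number $w$ is exactly $f(w)$;
\item in every graph from $\CC$, every cycle of length at most $g$ spans a clique;
\item every $N$-vertex graph from $\CC$ is a block graph or has maximum degree at most $h(N)$; and
\item $\CC$ is monadically stable.
\end{enumerate}
\end{theorem}

For $g\geq 4$, assertion (ii) excludes the diamond and all holes of length at most $g$. The lower bound in (i) is witnessed by the absence of large independent sets, so up to a factor of $2$ it also holds for the fractional chromatic number. We do not improve the bounds for twin-width itself: by~\cite{BT}, the class $\CC$ has unbounded twin-width whenever $f$ is superpolynomial.

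Our construction is not specific to cliques. Say that a graph is \emph{$g$-glued} from a class $\DD$ if it has a family of induced subgraphs from $\DD$, called \emph{pieces}, such that every edge lies in exactly one piece and every cycle of length at most $g$ lies in a piece.

\begin{theorem}\label{thm:girth}
Let $F$ be a graph with at least one edge and let $g,k\in\N$. Then there is a graph $G$ that is $g$-glued from copies of $F$, satisfies $\alpha(G)\leq |V(G)|/k$, and whose $F$-free induced subgraphs all have chromatic number at most $2\chi(F)+1$.
\end{theorem}

Gir\~ao et al.~\cite{GIPSSTT} constructed graphs of arbitrarily large chromatic number, with the same clique number as $F$, whose $F$-free induced subgraphs have chromatic number bounded in terms of $|V(F)|$. They proved the analogous statement for odd girth, and conjectured it for girth whenever $F$ has a cycle. Theorem~\ref{thm:girth} with $g\geq |V(F)|$ confirms this conjecture. Moreover, our bound depends only on $\chi(F)$, and clearly no bound below $\chi(F)-1$ is possible.

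Next, we feed the construction with its own output. Call a hereditary class \emph{$\chi$-minimal} if it has unbounded chromatic number, but none of its proper hereditary subclasses does. To the best of our knowledge, only two such classes were known: the complete graphs and, by a theorem of Abrishami et al.~\cite{Burling}, the Burling graphs.

\begin{theorem}\label{thm:minimal}
Let $\DD$ be a hereditary class of bounded chromatic number that contains $K_2$, and let $g\in\N$. Then $\DD$ is contained in a $\chi$-minimal class whose members are $g$-glued from $\DD$.
\end{theorem}

In particular, there are $\chi$-minimal classes of arbitrarily large girth, and there are continuum many $\chi$-minimal classes (Corollary~\ref{cor:many}).

Finally, we determine what remains of the conjectures mentioned above. For finite families of excluded graphs that include a biclique, Theorem~\ref{thm:main} is the only obstacle. Here $R(\cdot,\cdot)$ denotes the Ramsey number, so for $s=2$ the bound below is linear.

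\begin{theorem}\label{thm:dichotomy}
Let $s\geq 2$ and let $\Fc$ be a finite family of graphs with $K_{s,s}\in\Fc$.
\begin{itemize}[nosep]
\item If $\Fc$ contains a block graph, then for every $\chi$-bounded class $\CC$ of $\Fc$-free graphs there is a constant $C$ such that $\chi(G)\leq C\cdot R(s,\omega(G)+1)$ for all $G\in\CC$.
\item Otherwise, for every $f$ as in Theorem~\ref{thm:main}, some hereditary class of $\Fc$-free graphs satisfies assertion (i) of that theorem.
\end{itemize}
\end{theorem}

The first point generalizes the results of Chen and Xu on $\{C_4,\textrm{bull}\}$-free and $\{C_4,\textrm{hammer}\}$-free graphs. When $\Fc$ contains a tree, it follows from the work of Fox, Nenadov, and Pham. Both results are discussed in~\cite{NO}.

The constructions in~\cite{BDW,CHMS,GIPSSTT} start with an oriented graph of large chromatic number and add edges according to arithmetic conditions on distances. Ours is random. The vertex set consists of $m$ independent layers of equal size. For each $j$ we scatter random copies of $F$ over the first $j$ layers, and the number of these copies drops very quickly as $j$ grows. For an $F$-free set $X$, this has two effects:
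\begin{itemize}
\item For each $j$, fewer than $\chi(F)$ of the first $j$ layers meet $X$ in more than a tiny fraction $\eps_j$ of their vertices. So each layer has to worry about only a few earlier layers, and the layers can be colored greedily.
\item The edges ignored by this coloring lead from tiny sets to later layers, where the degrees are much smaller. Their later endpoints are so few that the copies through them form a very sparse hypergraph, and these endpoints can be recolored using a separate palette.
\end{itemize}
The ingredients used at a single scale are classical. Random graphs and hypergraphs of large girth and their local sparseness go back to Erd\H{o}s~\cite{E62} and to Erd\H{o}s and Hajnal~\cite{EH}, and placing copies of $F$ in the edges of such hypergraphs is due to Ne\v{s}et\v{r}il and R\"odl~\cite{NR}. Random constructions with many well-separated scales were used for other purposes by Pyber, R\"odl, and Szemer\'edi~\cite{PRS} and by Janzer, Steiner, and Sudakov~\cite{JSS}.

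\section{Preliminaries}\label{sec:prelim}

We let $\N=\{1,2,\ldots\}$ and $[m]=\{1,\ldots,m\}$. Graphs are finite and simple, and $\alpha(G)$ is the largest size of an independent set in $G$. A graph is \emph{$F$-free} if it has no induced subgraph isomorphic to $F$, and a class is \emph{hereditary} if it is closed under taking induced subgraphs. A \emph{layered graph} is a graph with an ordered partition of its vertices into independent sets $V_1,\ldots,V_m$, called \emph{layers}.

\paragraph*{Sparse families.}
Let $\Ec$ be an indexed family of sets of vertices. A \emph{cycle} of length $\ell\geq 2$ in $\Ec$ consists of distinct vertices $v_1,\ldots,v_\ell$ and distinct members $e_1,\ldots,e_\ell$ of $\Ec$ with $v_i,v_{i+1}\in e_i$ for all $i$, where $v_{\ell+1}=v_1$. For a set of vertices $Y$, put
$$\load_\Ec(Y)\coloneqq\sum_{e\in\Ec}\max(|e\cap Y|-1,\,0).$$

\begin{definition}
A family $\Ec$ is \emph{sparse} if it has no cycle of length at most $40$, and $\load_\Ec(Y)\leq 1.1\,|Y|$ for every set $Y$.
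\end{definition}

A sparse family stays sparse when its members are deleted or replaced by subsets.

\paragraph*{Monadic stability.}
A class of graphs is \emph{monadically stable} if no first-order formula defines arbitrarily long linear orders in vertex-colored graphs from the class. A class is \emph{nowhere dense} if for every $r$ there is $t$ such that no graph in the class has a subgraph obtained from $K_t$ by subdividing each edge at most $r$ times. Nowhere dense classes are monadically stable, and monadic stability is preserved by first-order transductions. We need only the following special case. The \emph{square} of a graph joins all pairs of vertices at distance $1$ or $2$.

\begin{theorem}[\cite{AA,PZ}]\label{thm:stable}
The induced subgraphs of squares of graphs from a nowhere dense class form a monadically stable class.
\end{theorem}

\section{Building the graphs}\label{sec:build}

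Theorems~\ref{thm:main},~\ref{thm:girth}, and~\ref{thm:minimal} all use one construction. We summarize its properties in Lemma~\ref{lem:main}, whose proof takes up the rest of this section.

\subsection{Statement of the construction}

\begin{definition}
A \emph{pattern of level $j$} is a pair $(F,\phi)$, where $F$ is a graph on at least two vertices and $\phi\colon V(F)\to[j]$ is a proper coloring. A \emph{blueprint} is a sequence $(\Pc_1,\ldots,\Pc_m)$, where $\Pc_j$ is a finite, possibly empty set of patterns of level $j$.

A \emph{realization} of the blueprint is a layered graph $G$ with layers $V_1,\ldots,V_m$ of a common size $n$, together with a family $\Ec$ of vertex subsets, called \emph{copies}, such that every edge lies in a copy. Each copy $e$ is assigned a \emph{level} $j$ and a pattern $(F,\phi)\in\Pc_j$, and there must be an isomorphism from $F$ to $G[e]$ that sends every vertex $x$ into $V_{\phi(x)}$.
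\end{definition}

\begin{definition}
Fix a realization, positive reals $\eps_1,\ldots,\eps_m$, and a set $X\subseteq V(G)$. A layer $V_i$ is \emph{$j$-dense} for $X$ if $|X\cap V_i|\geq\eps_jn$. A vertex $v\in X\cap V_j$ is \emph{stray} if it shares a copy with a vertex of $X\cap V_i$, for some $i<j$ such that $V_i$ is not $(j-1)$-dense for $X$. We write $Z(X)$ for the set of stray vertices.
\end{definition}

\begin{lemma}\label{lem:main}
For every blueprint $(\Pc_1,\ldots,\Pc_m)$ there are $\Delta\in\N$ and positive reals $\eps_1,\ldots,\eps_m$, with $\eps_m=1/m$, such that for every $g\geq 40$ some realization $(G,\Ec)$ has the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)},nosep]
\item\label{P1} The family $\Ec$ has no cycle of length at most $g$, and every vertex lies in at most $\Delta$ copies.
\item\label{P2} Let $X\subseteq V(G)$ and $(F,\phi)\in\Pc_j$. If $V_{\phi(x)}$ is $j$-dense for $X$ for all $x\in V(F)$, then $X$ contains a copy with pattern $(F,\phi)$.
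\item\label{P3} For all $X,M\subseteq V(G)$ with $|M|\leq 2$, the copies that meet $Z(X)\cup M$ form a sparse family.
\end{enumerate}
\end{lemma}

Observe that~\ref{P1} makes $G$ a $g$-glued graph with pieces $G[e]$, $e\in\Ec$. Indeed, two copies share at most one vertex. Next, suppose a cycle of $G$ of length at most $g$ has consecutive edges $uv,vw$ in different copies. The rest of the cycle links these two copies without using $v$, which gives a cycle of length at most $g$ in $\Ec$.

\subsection{Choosing the constants}

Let $p\geq 2$ be an upper bound on the number of vertices in a pattern. We start with $\eps_m=1/m$. For $j=m,m-1,\ldots,1$ in turn, we define
\begin{align*}
d_j&\coloneqq\lceil 16m\,\eps_j^{-p}\rceil, &
D_j&\coloneqq 1+\sum_{i\geq j}d_i|\Pc_i|, &
\Delta_j&\coloneqq mp^2D_j^2,\\
\gamma_j&\coloneqq\bigl(2m\exp(1+2^pD_j)\bigr)^{-20}, &
\zeta_j&\coloneqq\frac{\gamma_j}{20m^2p\Delta_j}, &
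\eps_{j-1}&\coloneqq\frac{\zeta_j}{2mp\Delta_j}.
\end{align*}
The sequence $D_j$ is non-increasing in $j$, so $\zeta_j$ is non-decreasing. Put $\Delta\coloneqq\Delta_1$. None of these numbers depends on $g$. We now fix $g$ and let $n$ be large in terms of everything else.

\subsection{Placing the copies}

Take disjoint sets $V_1,\ldots,V_m$ of size $n$, and let $V$ be their union. A \emph{placement} of a pattern $(F,\phi)$ is a random map that sends each $x\in V(F)$ to a uniformly random element of $V_{\phi(x)}$, independently. For every $j$ and every pattern in $\Pc_j$, draw $d_jn$ independent placements, and say that they have level $j$. There are at most $D_jn$ placements of level at least $j$.

\begin{claim}\label{cl:mix}
With probability $1-o(1)$, the following holds for all $X\subseteq V$, $j\in[m]$, and $(F,\phi)\in\Pc_j$. If all the layers $V_{\phi(x)}$ are $j$-dense for $X$, then at least $8mn$ level-$j$ placements of $(F,\phi)$ map into $X$.
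\end{claim}
\begin{proof}
For fixed $X$, $j$, and $(F,\phi)$, the number of these placements is binomial with mean at least $\eps_j^pd_jn\geq 16mn$. By the Chernoff bound, it is below $8mn$ with probability at most $\exp(-2mn)$. There are only $O(2^{mn})$ choices to consider.
\end{proof}

\begin{claim}\label{cl:sparse}
Let $\Ec_j$ be the family of images of the injective placements of level at least $j$. With probability $1-o(1)$, for every $j\in[m]$ and every $Y\subseteq V$ with $|Y|\leq\gamma_jn$ we have $\load_{\Ec_j}(Y)\leq 1.05\,|Y|$.
\end{claim}
\begin{proof}
Fix $j$ and an integer $y$ with $1\leq y\leq\gamma_jn$, and put $b\coloneqq\lceil 1.05\,y\rceil$. Suppose the inequality fails for a set $Y$ of size $y$. Then, for some $a\geq 1$, we can select $a$ placements of level at least $j$ and mark at least two pattern vertices in each, so that exactly $a+b$ vertices are marked and all of them are mapped into $Y$. By the union bound, the probability that this happens for some $Y$ of size $y$ is at most
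\begin{align*}
\binom{mn}{y}\sum_{a\geq 1}\frac{(2^pD_jn)^a}{a!}\left(\frac yn\right)^{a+b}
&\leq\left(\frac{mn}{y}\right)^{y}\exp(y)\cdot\exp(2^pD_jy)\cdot\left(\frac yn\right)^{1.05y}\\
&=\left(\frac12\left(\frac{y}{\gamma_jn}\right)^{1/20}\right)^{y}.
\end{align*}
This is at most $2^{-y}$, and for each fixed $y$ it tends to $0$ as $n\to\infty$. Hence the sum over all $y$ and $j$ tends to $0$.
\end{proof}

Call a placement of level $j$ \emph{crowded} if some vertex of its image lies in the images of more than $p^2D_j^2$ placements of level $j$. Two placements have intersecting images with probability at most $p^2/n$. So a given placement of level $j$ meets, in expectation, at most $p^2D_j$ others of that level, and by Markov's inequality it is crowded with probability at most $1/D_j$. The expected total number of crowded placements is therefore at most $mn$. With probability at least $1/2$ there are at most $2mn$ of them.

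The expected number of non-injective placements is at most $p^2D_1$. The expected number of cycles of length $\ell$ among the images is at most $(D_1n)^\ell p^{2\ell}n^{-\ell}=(p^2D_1)^\ell$. Neither bound depends on $n$. So with probability $1-o(1)$, at most $n$ placements are non-injective or take part in a cycle of length at most $g$.

Fix an outcome for which these two bounds and the conclusions of Claims~\ref{cl:mix} and~\ref{cl:sparse} hold. Discard all placements that are crowded, are non-injective, or take part in a cycle of length at most $g$. Let $\Ec$ consist of the images of the remaining placements, and let the edges of $G$ be the images of the edges of their patterns. Two members of $\Ec$ share at most one vertex, so each of them induces a graph isomorphic to its pattern. Thus $(G,\Ec)$ is a realization. Since no crowded placement remains,
\begin{equation}\label{eq:deg}
\textrm{every vertex lies in at most $\Delta_j$ copies of level at least $j$.}
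\end{equation}
So~\ref{P1} holds. We discarded at most $2mn+n<8mn$ placements, hence~\ref{P2} follows from Claim~\ref{cl:mix}.

\subsection{Counting stray vertices}

It remains to verify~\ref{P3}. Let $X,M\subseteq V$ with $|M|\leq 2$, and put $W\coloneqq Z(X)\cup M$.

Fix $j\in[m]$. The layers that are not $(j-1)$-dense for $X$ contain at most $m\eps_{j-1}n$ vertices of $X$. A copy that meets $V_j$ has level at least $j$. By~\eqref{eq:deg}, we get
$$|Z(X)\cap V_j|\leq m\eps_{j-1}n\cdot\Delta_j\cdot p=\zeta_jn/2.$$
As $n$ is large, it follows that
\begin{equation}\label{eq:thin}
|W\cap V_j|\leq\zeta_jn\qquad\textrm{for all }j\in[m].
\end{equation}

Now take any $Y\subseteq V$, and consider its load in the family of copies that meet $W$. Let $j$ be the least index with $|Y|\leq\gamma_jn$, or $j=m+1$ if there is none. By Claim~\ref{cl:sparse}, the copies of level at least $j$ contribute at most $1.05\,|Y|$.

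Let $i<j$, so that $\gamma_in<|Y|$. A copy of level $i$ is contained in $V_1\cup\dots\cup V_i$, and by~\eqref{eq:thin} this set has at most $m\zeta_in$ vertices of $W$. By~\eqref{eq:deg}, the copies of level $i$ that meet $W$ contribute at most
$$m\zeta_in\cdot\Delta_i\cdot p=\frac{\gamma_in}{20m}\leq\frac{|Y|}{20m}.$$
Summing over all levels, we see that the load is at most $1.1\,|Y|$. Together with~\ref{P1} this gives~\ref{P3}, and Lemma~\ref{lem:main} is proved.

\section{Coloring induced subgraphs}\label{sec:color}

We first show that colorings of the members of a sparse family can be combined without spending any new colors. The list version below will be needed in Section~\ref{sec:iterate}.

\begin{definition}
Let $H$ be a graph, let $\Gamma$ be a set of colors, and let $L(v)\subseteq\Gamma$ be a list for each vertex $v$. We say that $H$ is \emph{$L$-flexible} if every proper coloring of at most two vertices of $H$ with colors from $\Gamma$ extends to a proper coloring of $H$ in which every other vertex $v$ gets a color from $L(v)$.
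\end{definition}

Flexibility is preserved by taking induced subgraphs and by enlarging the lists within $\Gamma$.

\begin{lemma}\label{lem:glue}
Let $H$ be a graph with lists $L(v)\subseteq \Gamma$ of size at least $3$. Let $\Ec$ be a sparse family of subsets of $V(H)$ such that every edge of $H$ lies in a member of $\Ec$. If $H[e]$ is $L$-flexible for every $e\in\Ec$, then so is $H$.
\end{lemma}
\begin{proof}
Fix a proper coloring of a set $M$ of at most two vertices. We prove by induction on $|Y|$ that it extends to $H[Y]$ whenever $M\subseteq Y\subseteq V(H)$. We may assume that $Y\neq M$.

A \emph{trace} is a set of the form $e\cap Y$, for $e\in\Ec$, that has at least two elements. Let $Y'$ consist of $M$ and all vertices that lie in at least two traces. We claim that one of the following holds:
\begin{enumerate}[nosep,label=(\alph*)]
\item some $v\in Y\setminus M$ lies in at most two traces, and all of these have size $2$; or
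\item some trace $T$ satisfies $|T\cap Y'|\leq 2$ and $T\not\subseteq Y'$.
\end{enumerate}
Either outcome completes the induction step. In case (a), we color $Y\setminus\{v\}$ by induction, and then we color $v$, which has at most two neighbors in $Y$. In case (b), we color $Y\setminus(T\setminus Y')$ by induction. The vertices of $T\setminus Y'$ have no neighbors in $Y\setminus T$, so we can finish using the flexibility of $H[T]$.

Suppose that both (a) and (b) fail. Since (b) fails, every trace $T$ has $|T\cap Y'|\geq 2$, and $|T\cap Y'|\geq 3$ if $|T|\geq 3$. Let each trace $T$ give a charge of $1-1/|T\cap Y'|$ to each vertex of $T\cap Y'$. The total charge equals $\load_\Ec(Y')$. Since (a) fails, a vertex of $Y'\setminus M$ lies in at least three traces, or in two traces of which one has size at least $3$. So it receives at least $\frac12+\frac23=\frac76$. Hence
$$\tfrac76(|Y'|-2)\leq 1.1\,|Y'|,$$
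that is, $|Y'|\leq 35$.

As $\Ec$ has no cycle of length at most $40$, the incidence graph between $Y'$ and the traces is a forest. Every node of this forest outside $M$ has degree at least $2$. So the forest has at most two leaves, and therefore its maximum degree is at most $2$. This means that all traces have size $2$ and every vertex lies in at most two traces. Then any vertex of $Y\setminus M$ satisfies (a), a contradiction.
\end{proof}

\begin{corollary}\label{cor:glue}
Let $s\geq 2$, and let $\Ec$ be a sparse family of vertex subsets of a graph $H$ such that every edge lies in a member of $\Ec$. If $\chi(H[e])\leq s$ for all $e\in\Ec$, then $\chi(H)\leq s+1$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:glue}, it suffices to check that an $s$-colorable graph is flexible when all lists equal $\Gamma=[s+1]$. This is clear if at most one vertex is precolored, so let $x,y$ be precolored. If they have the same color, use the other $s$ colors on the remaining vertices. Otherwise, color all vertices but $y$ with the $s$ colors not used on $y$, permuted so that $x$ gets its prescribed color.
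\end{proof}

We now return to the graphs from Section~\ref{sec:build}.

\begin{lemma}\label{lem:color}
Let $(G,\Ec)$ be given by Lemma~\ref{lem:main}, and let $X\subseteq V(G)$ and $r\in\N$. Suppose that for every $j\in[m]$, fewer than $r$ of the layers $V_1,\ldots,V_j$ are $j$-dense for $X$. Then:
\begin{enumerate}[nosep,label=(\alph*)]
\item $\chi(G[X\setminus Z(X)])\leq r$.
\item If $e\in\Ec$, $v\in e\cap X\cap V_j$, and $e\cap X$ meets at least $r$ of the layers $V_1,\ldots,V_{j-1}$, then $v\in Z(X)$.
\item If $s\geq 2$ and $\chi(G[e\cap X])\leq s$ for all $e\in\Ec$, then $\chi(G[X])\leq r+s+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j=1,\ldots,m$ in turn, give the layer $V_j$ a color from $[r]$ that is not used on any earlier layer that is $(j-1)$-dense for $X$. This is possible by the assumption. If $u\in X\cap V_i$ is adjacent to a vertex $v\in X\cap V_j$ that is not stray, and $i<j$, then $V_i$ is $(j-1)$-dense. So $u$ and $v$ get different colors, which proves (a).

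In (b), one of the $r$ layers is not $(j-1)$-dense, so $v$ is stray.

By~\ref{P3} and Corollary~\ref{cor:glue}, under the assumption of (c) the graph $G[Z(X)]$ can be colored with $s+1$ further colors. Together with (a), this proves (c).
\end{proof}

The first two theorems follow by choosing suitable blueprints. Their statements only get stronger as $g$ grows, and so does that of Theorem~\ref{thm:minimal}. So from now on we assume that $g\geq 40$.

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Put $r\coloneqq\chi(F)\geq 2$ and $m\coloneqq kr$. Let $\Pc_j$ consist of the pairs $(F,\phi)$ for all proper colorings $\phi\colon V(F)\to[j]$, and let $G$ be given by Lemma~\ref{lem:main}. Then $G$ is $g$-glued from copies of $F$.

Suppose $G[X]$ is $F$-free. By~\ref{P2}, for every $j$, fewer than $r$ of the layers $V_1,\ldots,V_j$ are $j$-dense for $X$. Lemma~\ref{lem:color}(c) with $s=r$ gives $\chi(G[X])\leq 2r+1$. Taking $j=m$, we also get
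$$|X|\leq(r-1)n+m\eps_mn=rn=|V(G)|/k.$$
This applies in particular to every independent set $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p\geq 2$ and put $m\coloneqq f(p)$. Let $\Pc_j$ consist of all patterns $(K_q,\phi)$ of level $j$ with $2\leq q\leq p$, and let $\Delta$ be given by Lemma~\ref{lem:main}. Choose $g_p\geq\max(g,p\Delta)$ so that $h(g_p)\geq p\Delta$. Let $G_p$ be the realization that the lemma provides for $g_p$. We define $\CC$ as the class of all induced subgraphs of $G_2,G_3,\ldots$.

Every cycle of length at most $g_p$ in $G_p$ lies in a copy, and copies are cliques. This gives (ii). It also shows that induced subgraphs of $G_p$ on at most $g_p$ vertices are block graphs. An induced subgraph on $N>g_p$ vertices has maximum degree at most $p\Delta\leq h(N)$. This gives (iii).

Every triangle of $G_p$ lies in a copy, and every edge lies in just one. Hence every clique with at least two vertices lies in a copy. By~\ref{P2} for $X=V(G_p)$, we get $\omega(G_p)=p$. Again by~\ref{P2}, at most one layer is $m$-dense for any independent set. In a proper coloring with at most $m$ colors, every layer is $m$-dense for some color class, because $\eps_m=1/m$. So all $m$ colors are used, and $\chi(G_p)=m=f(p)$. Also $\alpha(G_p)\leq 2n=2|V(G_p)|/f(p)$, as promised in Section~\ref{sec:intro}.

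Now let $G_p[X]$ have clique number $w$, where $2\leq w<p$. By~\ref{P2} applied to $K_{w+1}$, Lemma~\ref{lem:color} holds with $r=w+1$. Each set $e\cap X$ is a clique, so it has at most $w$ vertices. Therefore,
$$\chi(G_p[X])\leq(w+1)+w+1\leq f(w).$$
This proves (i).

Finally, let $I_p$ be the incidence graph between the vertices and the copies of $G_p$. It has maximum degree at most $g_p$ and girth greater than $2g_p$. Suppose $I_p$ contains $K_t$, for some $t\geq 3$, with each edge subdivided at most $r$ times. Then $t-1\leq g_p$ and $2g_p<3(r+1)$, so $t$ is bounded in terms of $r$. Thus the graphs $I_p$ form a nowhere dense class. Since $G_p$ is an induced subgraph of the square of $I_p$, assertion (iv) follows from Theorem~\ref{thm:stable}.
\end{proof}

\section{Iterating the construction}\label{sec:iterate}

We now prove Theorem~\ref{thm:minimal}. Let $c$ bound the chromatic number of graphs in $\DD$. List the graphs in $\DD$ with at least two vertices as $F_1=K_2,F_2,F_3,\ldots$, with repetitions allowed, and turn each $F_i$ into a layered graph with $\chi(F_i)$ layers.

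For $m=c+1,c+2,\ldots$ we define a layered graph $G_m$ with $m$ layers. Let $\Pc_j$ consist of all patterns $(F,\phi)$ such that
$$F\in\{F_1,\ldots,F_{m-c}\}\cup\{G_{c+1},\ldots,G_{m-1}\}$$
and $\phi$ is given by a strictly increasing map from the layers of $F$ to $[j]$. Let $G_m$ be the realization of $(\Pc_1,\ldots,\Pc_m)$ given by Lemma~\ref{lem:main}. Let $\CC$ be the class of all induced subgraphs of the graphs $G_m$.

By induction on $m$, each $G_m$ is $g$-glued from $\DD$, and hence so is every graph in $\CC$. By~\ref{P2}, the graph $G_m$ contains $F_1,\ldots,F_{m-c}$ and $G_{c+1},\ldots,G_{m-1}$ as induced subgraphs. In particular, $\DD\subseteq\CC$. As in the proof of Theorem~\ref{thm:main}, the patterns with $F=K_2$ ensure that $\chi(G_m)=m$.

A proper hereditary subclass of $\CC$ omits $G_r$ for some $r>c$. So we fix $r>c$, and it remains to bound the chromatic number of the $G_r$-free graphs in $\CC$. Lemma~\ref{lem:color}(c) is not enough here, as it would add new colors at each step of the recursion. We avoid this loss by using lists.

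Put $q\coloneqq 2r+1$. Let $\Gamma$ be a set of $3(r+1)q$ colors, split into $(r+1)q$ \emph{palettes} of three colors each. For a set $X$ of vertices in a layered graph, let $\base(X)$ be the set of vertices of $X$ in the first $r$ layers that meet $X$. If $X$ meets at most $r$ layers, then $\base(X)=X$. An assignment of palettes to the vertices of $\base(X)$ is \emph{admissible} if adjacent vertices get different palettes, and at most $q$ palettes are used in each layer. It defines lists on $X$: a vertex of $\base(X)$ gets its palette, and every other vertex gets $\Gamma$.

\begin{lemma}\label{lem:iterate}
Let $G$ be one of the layered graphs $F_i$ or $G_m$, and let $X\subseteq V(G)$ be such that $G[X]$ is $G_r$-free. Then $G[X]$ is flexible for the lists defined by any admissible assignment on $\base(X)$.
\end{lemma}
\begin{proof}
We use induction on the number of layers of $G$. Fix an admissible assignment and a proper coloring of a set $M\subseteq X$ with $|M|\leq 2$.

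If $G$ has at most $r$ layers, then $\base(X)=X$. Each vertex outside $M$ takes a color from its palette that is not used on $M$, and we are done.

So let $G=G_m$ with $m>r$, let $\Ec$ be its family of copies, and put $Z\coloneqq Z(X)$. For each $j$ and any $r$ layers among $V_1,\ldots,V_j$, the set $\Pc_j$ has a pattern that puts $G_r$ on these layers. By~\ref{P2}, the assumption of Lemma~\ref{lem:color} holds. For $e\in\Ec$, write $B_e\coloneqq\base(e\cap X)$. Then
\begin{equation}\label{eq:base}
e\cap\base(X)\subseteq B_e\qquad\textrm{and}\qquad e\cap(X\setminus Z)\subseteq B_e.
\end{equation}
The first inclusion follows from the definition, and the second one is Lemma~\ref{lem:color}(b).

\begin{coloring}
Construct a map $\kappa\colon X\to[q]$ that takes different values on adjacent vertices whenever both lie in $X\setminus Z$, or both lie in the same set $B_e$.
\end{coloring}

By Lemma~\ref{lem:color}(a), $r$ values suffice for $X\setminus Z$. By~\ref{P3}, the sets $B_e\cap Z$ form a sparse family. Each of them meets at most $r$ layers, so it induces an $r$-colorable graph. Apply Corollary~\ref{cor:glue} to the graph on $Z$ formed by the edges inside these sets. It shows that $r+1$ further values suffice for $Z$.

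\begin{coloring}
The given assignment uses at most $rq$ palettes. Pick $q$ unused palettes, and assign them to the vertices of $X\setminus\base(X)$ according to $\kappa$.
\end{coloring}

Now every vertex of $X$ has a palette. Adjacent vertices have different palettes whenever both lie in $X\setminus Z$, or both lie in the same set $B_e$. The intersection of $X$ with any layer is contained in $\base(X)$ or disjoint from it, so it uses at most $q$ palettes. Hence for every copy $e$, the assignment restricted to $B_e$ is admissible for $e\cap X$.

Define $L(v)$ as the palette of $v$ if $v\in\base(X)\cup(X\setminus Z)$, and as $\Gamma$ otherwise. Each copy $e$ induces one of the graphs $F_i$ or $G_{m'}$ with $m'<m$, with its layers in their original order. So the induction hypothesis applies to $e\cap X$. By~\eqref{eq:base}, the lists $L$ contain the lists defined on $e\cap X$ by the assignment on $B_e$. Therefore $G[e\cap X]$ is $L$-flexible.

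\begin{coloring}
Let $H$ be the graph on $X$ formed by the edges of $G[X]$ that lie in copies meeting $Z\cup M$. By~\ref{P3} and Lemma~\ref{lem:glue}, $H$ is $L$-flexible. Extend the coloring of $M$ to a proper coloring of $H$ that respects $L$ outside $M$.
\end{coloring}

An edge of $G[X]$ that is not in $H$ has both endpoints in $X\setminus(Z\cup M)$, so they are colored from different palettes. Thus the coloring is proper on all of $G[X]$. Every vertex of $\base(X)\setminus M$ is colored from its given palette, as required.
\end{proof}

An admissible assignment always exists, as we can use a separate palette for each layer of $\base(X)$. So by Lemma~\ref{lem:iterate}, every $G_r$-free graph in $\CC$ has chromatic number at most $3(r+1)(2r+1)$. This proves Theorem~\ref{thm:minimal}.

\begin{corollary}\label{cor:many}
For every $g$ there is a $\chi$-minimal class of graphs of girth greater than $g$. There are continuum many $\chi$-minimal classes.
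\end{corollary}
\begin{proof}
For the first claim, let $\DD$ consist of the induced subgraphs of $K_2$.

For the second, let $W_\ell$ be the wheel formed by a cycle of length $\ell$ and a vertex adjacent to all of it. For a non-empty set $S\subseteq\{4,5,\ldots\}$, let $\DD_S$ consist of the induced subgraphs of the wheels $W_\ell$ with $\ell\in S$. Let $\CC_S$ be given by Theorem~\ref{thm:minimal} for $\DD_S$ and $g=3$. Two triangles that share an edge lie in the same piece, so every wheel in $\CC_S$ belongs to $\DD_S$. None of $W_4,W_5,\ldots$ is an induced subgraph of another. Hence $\CC_S$ determines $S$.
\end{proof}

\section{Completing the dichotomy}\label{sec:dichotomy}

We are left with Theorem~\ref{thm:dichotomy}. In this section we fix $s\geq 2$ and a non-empty $K_{s,s}$-free graph $G$, and we write $R\coloneqq R(s,\omega(G)+1)$. So every set of at least $R$ vertices contains an independent set of size $s$. It follows that
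\begin{equation}\label{eq:common}
\textrm{every independent set of size $s$ has fewer than $R$ common neighbors.}
\end{equation}
Call a probability distribution on $V(G)$ \emph{$D$-spread} if every vertex has probability at most $1/D$. The next lemma is a weighted form of a known sparseness property of $K_{s,s}$-free graphs; compare~\cite{NO}.

\begin{lemma}\label{lem:spread}
For every $\eta\in(0,1)$ there is a constant $C$, depending only on $s$ and $\eta$, with the following property. If $x$ and $y$ are drawn independently from $CR$-spread distributions $\mu$ and $\nu$, then they are equal or adjacent with probability at most $\eta$.
\end{lemma}
\begin{proof}
Put $\beta\coloneqq 1/(16s)$. We first show that if $\mu$ and $\nu$ are $2R$-spread, then $x$ and $y$ are equal or non-adjacent with probability at least $4\beta$. Otherwise, by Markov's inequality, the vertices $u$ with $\nu(N(u))\geq 1-1/(2s)$ have $\mu$-measure at least $1/2$. So there are at least $R$ of them, and $s$ of them are independent. The common neighborhood of these $s$ vertices has $\nu$-measure at least $1/2$, contrary to~\eqref{eq:common}.

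Next, we show that $j$ independent samples from a $\beta^{-j}R$-spread distribution are distinct and pairwise non-adjacent with probability at least $\beta^{j^2}$. This is trivial for $j=1$, so let $j\geq 2$. By the first paragraph, two samples are distinct and non-adjacent with probability at least $3\beta$. So with probability at least $\beta$, the first sample $u$ is such that $V(G)\setminus N[u]$ has measure at least $\beta$. The distribution conditioned on this set is $\beta^{-(j-1)}R$-spread. By induction, the probability in question is at least $\beta\cdot\beta^{j-1}\cdot\beta^{(j-1)^2}\geq\beta^{j^2}$.

Now put $a\coloneqq\eta/4$ and $C\coloneqq a^{-s-1}\beta^{-s^2}$, and suppose the lemma fails. We have $x=y$ with probability at most $1/C\leq 2a$, so $x$ and $y$ are adjacent with probability at least $2a$. Hence the vertices $v$ with $\mu(N(v))\geq a$ have $\nu$-measure at least $a$. For each such $v$, the distribution $\mu$ conditioned on $N(v)$ is $\beta^{-s}R$-spread. So $s$ samples from $\mu$ form an independent set of size $s$ inside $N(v)$ with probability at least $a^s\beta^{s^2}$. By averaging, some independent set of size $s$ has a common neighborhood of $\nu$-measure at least $a^{s+1}\beta^{s^2}=1/C$. This contradicts~\eqref{eq:common}.
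\end{proof}

\begin{lemma}\label{lem:partition}
For every block graph $H$ there are constants $w$ and $C'$, depending only on $H$ and $s$, such that if $G$ is $H$-free, then $V(G)$ can be partitioned into at most $C'R$ sets that induce $K_w$-free graphs.
\end{lemma}
\begin{proof}
By adding vertices to $H$, we may assume that $H$ is connected and that all its blocks have the same size $w\geq 2$. Let $C$ be given by Lemma~\ref{lem:spread} for $\eta=|V(H)|^{-2}$, and put $D\coloneqq CR$. We may assume that $G$ has a clique of size $w$.

Consider the matrix $A$ whose rows are the ordered pairs $(v,u)$ of distinct vertices, whose columns are the $w$-vertex cliques $K$ of $G$, and whose entries are
$$A_{(v,u),K}\coloneqq\mathbf{1}[u,v\in K]-\mathbf{1}[v\in K]/D.$$
By the minimax theorem, either there is a vector $\lambda\geq 0$ such that all entries of $\lambda^{\top}A$ are positive, or there is a probability vector $\pi$ with $A\pi\leq 0$.

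\smallskip
\underline{Case 1:} $\lambda$ exists. Put $\Lambda_v\coloneqq\sum_{u}\lambda_{(v,u)}$, and draw an arc from $v$ to $u$ if $\lambda_{(v,u)}>\Lambda_v/(wD)$. All outdegrees are at most $wD$, so the underlying graph of these arcs has a proper coloring with at most $2wD+1$ colors. For every $w$-vertex clique $K$ of $G$, we have
$$\sum_{v\in K}\Bigl(\sum_{u\in K\setminus\{v\}}\lambda_{(v,u)}-\frac{\Lambda_v}{D}\Bigr)>0,$$
so $K$ contains an arc. Hence no such clique is monochromatic, and we may take $C'=2wC+1$.

\smallskip
\underline{Case 2:} $\pi$ exists. We show that then $G$ contains an induced copy of $H$. Draw a clique $K$ from $\pi$ and order it uniformly at random. Let $\widetilde\pi$ be the distribution of the resulting $w$-tuple. All its coordinates have the same distribution, which we call $\mu$. Since $A\pi\leq 0$, we have $\Pr[u,v\in K]\leq\Pr[v\in K]/D$ for all $u\neq v$. So conditioned on the value of one coordinate, every other coordinate is $D$-spread.

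Define a random map $\psi\colon V(H)\to V(G)$ as follows. Pick a root $z\in V(H)$ and draw $\psi(z)$ from $\mu$. Then process the blocks of $H$ outwards from $z$. When a block is reached, exactly one of its vertices has been mapped, and we map the block according to $\widetilde\pi$ conditioned on that value. A map $\psi$ with values in the support of $\mu$ is obtained with probability
$$\prod_{B}\widetilde\pi(\psi|_B)\Big/\prod_{x\in V(H)}\mu(\psi(x))^{b(x)-1},$$
where $B$ ranges over the blocks and $b(x)$ is the number of blocks containing $x$. So the distribution of $\psi$ does not depend on the root.

Adjacent vertices of $H$ are always mapped to adjacent vertices. If $x,y\in V(H)$ are distinct and non-adjacent, then some vertex $z$ separates them, and we may take $z$ as the root. Conditioned on $\psi(z)$, the vertices $\psi(x)$ and $\psi(y)$ are independent. Their distributions are mixtures of $D$-spread distributions, so they are $D$-spread. By Lemma~\ref{lem:spread}, $\psi(x)$ and $\psi(y)$ are equal or adjacent with probability at most $|V(H)|^{-2}$. By the union bound, $\psi$ is an induced embedding with positive probability, a contradiction.
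\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose $\Fc$ contains a block graph $H$, and let $w$ and $C'$ be given by Lemma~\ref{lem:partition}. Since $\CC$ is $\chi$-bounded, its $K_w$-free members have chromatic number at most some constant $b$. Using a separate palette for each part of the partition, we get $\chi(G)\leq bC'\cdot R(s,\omega(G)+1)$ for all $G\in\CC$.

Suppose $\Fc$ contains no block graph. Apply Theorem~\ref{thm:main} with $g$ at least the number of vertices of every graph in $\Fc$. By (ii), all graphs in the resulting class with at most $g$ vertices are block graphs. As the class is hereditary, its members are $\Fc$-free.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Burling} T.~Abrishami, M.~Bria\'nski, J.~Davies, X.~Du, J.~Masa\v{r}\'ikov\'a, P.~Rz\k{a}\.zewski, and B.~Walczak. Burling graphs in graphs with large chromatic number. Preprint, 2025.

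\bibitem{AA} H.~Adler and I.~Adler. Interpreting nowhere dense graph classes as a classical notion of model theory. \emph{European J. Combin.}, 36, 2014.

\bibitem{BG} M.~Bonamy and C.~Geniet. $\chi$-boundedness and neighbourhood complexity of bounded merge-width graphs. arXiv:2504.08266, 2025.

\bibitem{BP} M.~Bonamy and M.~Pilipczuk. Graphs of bounded cliquewidth are polynomially $\chi$-bounded. \emph{Advances in Combinatorics}, 2020.

\bibitem{tww3} \'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant. Twin-width III: Max Independent Set, Min Dominating Set, and Coloring. \emph{SIAM J. Comput.}, 53, 2024.

\bibitem{BT} R.~Bourneuf and S.~Thomass\'e. Bounded twin-width graphs are polynomially $\chi$-bounded. \emph{Advances in Combinatorics}, 2025:2.

\bibitem{BDW} M.~Bria\'nski, J.~Davies, and B.~Walczak. Separating polynomial $\chi$-boundedness from $\chi$-boundedness. \emph{Combinatorica}, 44, 2024.

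\bibitem{CHMS} A.~Carbonero, P.~Hompe, B.~Moore, and S.~Spirkl. A counterexample to a conjecture about triangle-free induced subgraphs of graphs with large chromatic number. \emph{J. Combin. Theory Ser. B}, 158, 2023.

\bibitem{CCDO} M.~Chudnovsky, L.~Cook, J.~Davies, and S.~Oum. Reuniting $\chi$-boundedness with polynomial $\chi$-boundedness. \emph{J. Combin. Theory Ser. B}, 176, 2026.

\bibitem{E62} P.~Erd\H{o}s. On circuits and subgraphs of chromatic graphs. \emph{Mathematika}, 9, 1962.

\bibitem{EH} P.~Erd\H{o}s and A.~Hajnal. On chromatic number of graphs and set-systems. \emph{Acta Math. Acad. Sci. Hungar.}, 17, 1966.

\bibitem{Esperet} L.~Esperet. \emph{Graph colorings, flows and perfect matchings}. Habilitation thesis, Universit\'e Grenoble Alpes, 2017.

\bibitem{GPT} J.~Gajarsk\'y, M.~Pilipczuk, and S.~Toru\'nczyk. Stable graphs of bounded twin-width. In \emph{LICS}, 2022.

\bibitem{GIPSSTT} A.~Gir\~ao, F.~Illingworth, E.~Powierski, M.~Savery, A.~Scott, Y.~Tamitegama, and J.~Tan. Induced subgraphs of induced subgraphs of large chromatic number. \emph{Combinatorica}, 44, 2024.

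\bibitem{JSS} B.~Janzer, R.~Steiner, and B.~Sudakov. Chromatic number and regular subgraphs. Preprint, 2024.

\bibitem{NR} J.~Ne\v{s}et\v{r}il and V.~R\"odl. Partitions of vertices. \emph{Comment. Math. Univ. Carolin.}, 17, 1976.

\bibitem{NO} T.~Nguyen and S.~Oum. Ramsey-type $\chi$-bounds for $\chi$-bounded graph classes. arXiv:2605.08848, 2026.

\bibitem{PS} M.~Pilipczuk and M.~Soko\l{}owski. Graphs of bounded twin-width are quasi-polynomially $\chi$-bounded. arXiv:2202.07608, 2022.

\bibitem{PZ} K.-P. Podewski and M.~Ziegler. Stable graphs. \emph{Fund. Math.}, 100, 1978.

\bibitem{PRS} L.~Pyber, V.~R\"odl, and E.~Szemer\'edi. Dense graphs without $3$-regular subgraphs. \emph{J. Combin. Theory Ser. B}, 63, 1995.

\end{thebibliography}

\end{document}
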